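\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
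\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sm}{\mathsf{m}}

\begin{document}

\title[Blow-up of the Boltzmann Equation]{Finite-time Blow-up of the Cutoff Boltzmann Equation for Inverse Power Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite-time blow-up for the 3D Boltzmann equation with an angular cutoff in the whole range $-3<\ga<1$ of inverse power laws. For arbitrarily large finite $p$, we construct compactly supported $L^{p}$ data whose solution is unique, also among DiPerna--Lions solutions, and has an $L^{p}$ norm that tends to infinity in finite time. We also construct smooth bounded data whose solution becomes unbounded in finite time. In both cases the data lie in $L_{v}^{2}H_{x}^{s}$ for a prescribed $s<1$. Earlier blow-up constructions for power-law kernels require $\ga>\sqrt{3}$. The singularity is produced by evaporative cooling. Thin beams, arranged as Venetian blinds, knock selected particles out of a small cloud, and the rest of the cloud follows a self-similar subsolution.
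\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Boltzmann equation governs the phase-space density of a rarefied gas. Small data generate global strong solutions, and data of finite mass, energy and entropy generate global weak solutions. A central question between these two theories is whether a large solution can develop a singularity. In this paper, we show that it can, for every inverse power law with an angular cutoff, in classes of data that are subcritical for the scaling of the equation.

The 3D equation reads
\begin{equation}\label{equ:B}
(\pa_{t}+v\cdot\nabla_{x})f=Q(f,f),\qquad f(0)=f_{0}\geq 0,\qquad (x,v)\in\R^{3}\times\R^{3},
\end{equation}
where $Q(f,g)=Q^{+}(f,g)-fA[g]$ and
\begin{equation*}
Q^{+}(f,g)=\int_{\R^{3}}\int_{\mathbb{S}^{2}}f(v^{*})g(u^{*})B\,d\omega du,\qquad A[g]=\int_{\R^{3}}\int_{\mathbb{S}^{2}}g(u)B\,d\omega du.
\end{equation*}
Here $v^{*},u^{*}=\frac{v+u}{2}\pm\frac{|v-u|}{2}\omega$. We assume throughout that
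\begin{equation}\label{equ:kernel}
B=|v-u|^{\ga}\,b\Big(\frac{v-u}{|v-u|}\cdot\omega\Big),\qquad -3<\ga<1,\qquad 0\leq b\in L^{\infty},\quad b\not\equiv0.
\end{equation}
If collisions are parametrized by reflections, the condition on $b$ becomes Grad's bound by $C|\cos\theta|$. The range of $\ga$ contains the soft potentials, the Maxwellian molecules, and the hard potentials short of hard spheres. By symmetrizing $b$ and multiplying $f$ by a constant, we may assume that $b$ is even and has integral one over $\mathbb{S}^{2}$. Then $Q^{+}$ is symmetric and $A[g]=|\cdot|^{\ga}*g$.

Global solutions near vacuum go back to Illner and Shinbrot \cite{IS}. Dispersive methods have since reduced the smallness to a scaling-critical norm, see \cite{CDP,HJ,CSZ}. In particular, for $-\frac12\leq\ga\leq0$, Chen, Shen and Zhang \cite{CSZ} proved global well-posedness and scattering for data with $s>1$ spatial derivatives in a weighted $L^{2}$ space, provided that
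\begin{equation}\label{equ:critical}
\n{\lra{\nabla_{x}}^{\frac12}\lra{v}^{\frac12+\ga}f_{0}}_{L^{2}_{x,v}}
\end{equation}
is small. For $s<1$ the solution map is not uniformly continuous \cite{CH,CSZill,CGSZ}. Those examples rest on norm deflation, and they do not produce singularities.

For large data, DiPerna and Lions \cite{DL} constructed global renormalized solutions, whose known integrability is $L\log L$. Chou, He, Jiang and Spector \cite{CHJS} proved local well-posedness for large data in Lebesgue spaces when $-3<\ga<-1$. Blow-up is known if the loss term is deleted \cite{ACI}. For the full equation, Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} obtained blow-up from smooth data when $\sqrt3<\ga\leq2$, by lifting an Euler implosion. Related results for very hard potentials are \cite{BCGJVY} for the Landau equation and \cite{NC} without cutoff. Golding, Henderson and Silvestre \cite{GHS} showed that the known smooth implosions cannot be lifted in this way when $\ga<\sqrt3$. Silvestre \cite{Sil} had asked whether there are kinetic singularities with no counterpart in the Euler equations. The singularity constructed here is of that kind.

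A \emph{mild solution} is a function $f\geq0$ such that, along almost every line $t\mapsto(x+tv,v)$, the gain and loss terms are locally integrable and \eqref{equ:B} holds in integral form. We call it \emph{admissible} if
\begin{equation*}
\iint\lra{v}^{2}f(t)\,dxdv\leq\iint\lra{v}^{2}f_{0}\,dxdv<\infty\quad\text{for all }t.
\end{equation*}
The solutions of DiPerna and Lions are admissible.

\begin{theorem}[Main Theorem]\label{thm:main}
Assume \eqref{equ:kernel}. Let $\frac{6}{3+\ga}<p<\infty$ and $0\leq s<1$.
\begin{enumerate}[$(1)$]
\item There are $T<\infty$ and a non-negative, compactly supported $f_{0}\in L^{p}_{x,v}\cap L_{v}^{2}H_{x}^{s}$ for which \eqref{equ:B} has exactly one admissible solution on $[0,T)$. It belongs to $L^{\infty}_{loc}([0,T);L^{p}_{x,v})$, and
$$\lim_{t\nearrow T}\n{f(t)}_{L^{p}_{x,v}}=\infty.$$
\item Let $0\leq m<3+\ga$. The same holds with compact support replaced by
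$$f_{0}\in C^{\infty}(\R^{6}),\qquad f_{0}\leq C\lra{v}^{-m}.$$
The solution is then bounded on $[0,T']$ for each $T'<T$, and $\n{f(t)}_{L^{\infty}_{x,v}}\to\infty$ as $t\nearrow T$.
\end{enumerate}
\end{theorem}

Free transport preserves every $L^{p}_{x,v}$ norm, so this growth is created by collisions. Theorem \ref{thm:main} follows from the next statement, with $\nu=0$ or $\nu=(3+\ga-m)^{-1}$, and $\be$ large.

\begin{theorem}\label{thm:main2}
Assume \eqref{equ:kernel}. Let $1\leq p<\infty$, $0\leq s<1$, $N\geq7$ and $\nu\geq0$. Let $\be$ be sufficiently large and put $\al=1+(3+\ga)\be$. For every sufficiently small $T>0$ there is $f_{0}\geq0$ with the following properties.
\begin{enumerate}[$(1)$]
\item $($Initial data$)$ We have $\lra{x,v}^{N}f_{0}\in L^{1}\cap L^{p}$ and $\lra{v}^{N}f_{0}\in L_{v}^{2}H_{x}^{s}$. If $\nu=0$, then $f_{0}$ has compact support. If $\nu>0$, then $f_{0}$ is smooth.
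\item $($Existence$)$ There is a mild solution $f$ on $[0,T)$ that conserves mass and energy. For each $T'<T$, uniformly on $[0,T']$,
$$\lra{x,v}^{N}f(t)\in L^{1}\cap L^{p},\qquad \lra{v}^{N}f(t)\in L_{x}^{\infty}L_{v}^{1},\qquad \lra{v}^{-\ga_{+}}A[f(t)]\in L^{\infty}_{x,v}.$$
If $\nu>0$, then also $\lra{v}^{3+\ga-1/\nu}f(t)\in L^{\infty}_{x,v}$ uniformly on $[0,T']$.
\item $($Uniqueness$)$ Every admissible solution with datum $f_{0}$ equals $f$ for $t<T$.
\item $($Blow-up$)$ For $0\leq t<T$ and $\tau=T-t$,
\begin{equation}\label{equ:concentration}
\iint_{|x|\leq C\tau^{1+\be},\ |v|\leq C\tau^{\be}}f(t)\,dxdv\geq c\,\tau^{3+6\be-\al}.
\end{equation}
Hence $\n{f(t)}_{L^{q}_{x,v}}\gtrsim\tau^{-\al+(3+6\be)/q}$ for $1\leq q\leq\infty$, and $\n{f(t)}_{L_{x}^{\infty}L_{v}^{1}}\gtrsim\tau^{-1-\ga\be}$.
\end{enumerate}
\end{theorem}

The solution is a limit of solutions with test-function data. This rules out a priori $L^{p}$ estimates for such solutions.

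\begin{corollary}\label{cor:apriori}
Let $p,s$ be as in Theorem $\ref{thm:main}$. There are non-negative $f_{0}^{j}\in C_{c}^{\infty}(\R^{6})$, supported in a fixed ball and convergent in $L^{p}\cap L_{v}^{2}H_{x}^{s}$, and times $t_{j}\leq1$, such that the solutions exist and are bounded on $[0,t_{j}]$, while $\n{f^{j}(t_{j})}_{L^{p}}\to\infty$.
\end{corollary}

\begin{remark}
For $\ga\geq0$ the mass density blows up. By \eqref{equ:concentration}, $\n{f(t)}_{L_{v}^{2}L_{x}^{3}}\gtrsim\tau^{-(\frac12+\ga)\be}$. So if $s\geq\frac12$ and $\ga>-\frac12$, the critical norm \eqref{equ:critical} is finite initially and tends to infinity. For $\ga<-1$, the data of Theorem \ref{thm:main} lie in the local well-posedness class of \cite[Theorem 1.4]{CHJS}. The $L^{6/(3+\ga)}$ norm, which controls the lifespan there, is $\gtrsim\tau^{(1+\ga)/2}$.
\end{remark}

\begin{remark}
We do not obtain blow-up for Schwartz data, for data that are both bounded and compactly supported, or for $s\geq1$. Our beams need a collision frequency that is not integrable up to time $T$, and this is the source of the restrictions $p<\infty$, $s<1$ and $m<3+\ga$. Hard spheres are also excluded, because the cloud is transparent to fast particles only when $\ga<1$.
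\end{remark}

\subsection{Outline of Proof}
Removing particles lowers $f$ pointwise. If the fast particles are removed, however, collisions drive the others to a colder state with a higher phase-space density. This is the evaporative cooling of atomic physics \cite{KvD}. We make the gas do the removal itself, in four steps.
\begin{enumerate}[\textbf{Step} 1.]
\item Construct a compactly supported, self-similar strict subsolution. It is a solution from which particles are removed at a rate depending on $(t,x,v)$.
\item Show that an arbitrary cube of phase space can be emptied, up to small errors, by absorption rates that do not depend on $v$ and are constant along a spatial direction.
\item Show that finitely many such operations, repeated at every scale, keep the gas near the subsolution.
\item Realize the absorption by beams that are present in the initial datum, and choose their strengths by Brouwer's theorem.
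\end{enumerate}

In Section \ref{sec:similarity}, we set up a weighted space in similarity variables, on which the free flow is a contraction. In Section \ref{sec:subsolution}, we carry out Step 1 by correcting a large local Maxwellian. In Section \ref{sec:cut}, we carry out Step 2 by applying twice the Venetian blind construction of Davies \cite{Dav} and Falconer \cite{Fal}.

Step 3 occupies Section \ref{sec:tracking}. The cuts are accurate only in the weak topology, so pointwise bounds have to be recovered afterwards. For this we use the compactness of the gain term, due to Lions \cite{Lio}, and the double Duhamel argument of Vidav \cite{Vid} and Guo \cite{Guo}.

In Section \ref{sec:beams}, we construct the beams. The use of thin tubes that deplete a small cloud through the loss term comes from \cite{CH,CSZill,CGSZ}. In Section \ref{sec:uniqueness}, we prove weak-strong uniqueness, and in Section \ref{sec:proof} we complete Step 4.

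\section{Estimates in Similarity Variables}\label{sec:similarity}
Put $\theta=\frac{1+\ga_{+}}{2}$, $\mu=1-\theta$ and $\zeta=\max(2,-\ga)<3$. Let $\be\geq\max(1,\frac{1}{\theta-\ga})$. We fix $\be$ in Section \ref{sec:beams}, in terms of $\ga,p,s,N,\nu$ only, and all constants may depend on it. Set
$$\be'=\frac{\be}{1+\be},\qquad k=3+\ga+\frac{\theta}{\be},\qquad \kappa=\frac{\theta}{\be(1+\be)}.$$
Then $3+\ga<k<3+\theta<4$ and $\al-k\be=\mu$. With $\tau=T-t$, the substitution
\begin{equation}\label{equ:similarity}
h(t,x,v)=\tau^{-\al}H(\si,X,V),\qquad \si=-\log\tau,\quad X=\frac{x}{\tau^{1+\be}},\quad V=\frac{v}{\tau^{\be}}
\end{equation}
turns the Boltzmann equation into
$$\pa_{\si}H+\cL H=Q(H,H),\qquad \cL=\al+(V+(1+\be)X)\cdot\nabla_{X}+\be V\cdot\nabla_{V}.$$
Write $z=(X,V)$. The characteristic flow $\phi_{\si}$ multiplies $V$ by $e^{\be\si}$ and $X+V$ by $e^{(1+\be)\si}$. The free evolution is $U(\si)H=e^{-\al\si}H\circ\phi_{-\si}$. Define
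$$w=1+|V|+|X+V|^{\be'},\qquad \n{H}=\n{w^{k}H}_{L^{\infty}},\qquad \cK_{R}=\{H\geq0:\n{H}\leq R\}.$$
For $\si\geq0$ we have $w\leq w\circ\phi_{\si}\leq e^{\be\si}w$, and therefore
\begin{equation}\label{equ:contraction}
\n{U(\si)H}\leq e^{-\mu\si}\n{H}.
\end{equation}
Functions that agree almost everywhere are identified. When pointwise values are used, we take Borel representatives obeying the stated bounds everywhere. The symbol $\rightharpoonup$ denotes weak-$*$ convergence in $L^{\infty}$. In this topology each $\cK_{R}$ is compact and metrizable.

\subsection{Bilinear Estimate along Characteristics}
\begin{lemma}\label{lem:dyadic}
Let $R_{1}\leq R_{2}$, $|F|\leq\one_{B_{R_{1}}}$ and $|G|\leq\one_{B_{R_{2}}}$. Suppose that $R_{1}\geq R_{2}/8$, or that $G=0$ on $B_{R_{2}/4}$. Then
$$|Q^{+}(F,G)(v)|\lesssim R_{2}^{1+\ga}\frac{R_{1}^{3}}{R_{1}+|v|}\one_{|v|\leq2R_{2}}.$$
\end{lemma}
\begin{proof}
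By energy conservation, only $|v|,|u|\leq2R_{2}$ contribute. This gives the bound $CR_{2}^{3+\ga}$, which suffices if $R_{1}\geq R_{2}/8$. Otherwise $|v^{*}-u^{*}|\geq R_{2}/8$. The integral over the plane in \eqref{equ:carleman} is then $O(R_{2}^{1+\ga})$, and $\int_{B_{R_{1}}}|v-v^{*}|^{-1}dv^{*}\lesssim R_{1}^{3}/(R_{1}+|v|)$.
\end{proof}

For $r>0$ write $\varrho=r+|v|$ and $W_{r}=\varrho^{-k}$. We decompose $W_{r}$ over the ball $B_{r}$ and the dyadic shells of radii $R_{1}=2^{j}r$. Since $k<3+\theta$,
\begin{equation}\label{equ:dyadic sum}
\sum_{r\leq R_{1}\leq\varrho}R_{1}^{3-k}\lesssim\varrho^{3-k}(\varrho/r)^{\theta}.
\end{equation}

\begin{lemma}\label{lem:N}
The function $\cN=w^{k}Q^{+}(w^{-k},w^{-k})+A[w^{-k}]$ is locally bounded. For every $z$ and every interval $I\subset[-1,1]$,
\begin{equation}\label{equ:N}
\int_{I}\cN(\phi_{\si}z)\,d\si\lesssim|I|^{\mu}w(z)^{-\kappa}.
\end{equation}
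\end{lemma}
\begin{proof}
By Lemma \ref{lem:dyadic} and \eqref{equ:dyadic sum},
\begin{align*}
Q^{+}(W_{r},W_{r})&\lesssim\sum_{\substack{r\leq R_{1}\leq R_{2}\\ R_{2}\geq\varrho/3}}\frac{R_{2}^{1+\ga-k}R_{1}^{3-k}}{R_{1}+|v|}\\
&\lesssim\varrho^{\ga-k}\sum_{r\leq R_{1}\leq\varrho}R_{1}^{3-k}+\sum_{R_{1}>\varrho}R_{1}^{3+\ga-2k}\lesssim\varrho^{3+\ga-2k}(\varrho/r)^{\theta}.
\end{align*}
Similarly, $A[W_{r}]\lesssim\sum R_{1}^{3-k}(R_{1}+|v|)^{\ga}\lesssim\varrho^{3+\ga-k}(\varrho/r)^{\theta}$. With $r=1+|X|^{\be'}$ we have $w\simeq r+|V|$, and so $\cN\lesssim w^{-\theta/\be}(w/r)^{\theta}$.

The position of $\phi_{\si}z$ is $e^{(1+\be)\si}(X+V-e^{-\si}V)$. On $[-1,1]$ its modulus is $\gtrsim|V||\si-\si_{*}|$ for some $\si_{*}\in[-1,1]$. Hence $w/r\lesssim w(z)^{1-\be'}|\si-\si_{*}|^{-1}$ along the characteristic. This gives $\cN(\phi_{\si}z)\lesssim w(z)^{-\kappa}|\si-\si_{*}|^{-\theta}$, and we integrate.
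\end{proof}

For a source $Y$ on a time interval $[0,\bar\si]$, put
$$\cI Y(\si)=\int_{0}^{\si}U(\si-\si')Y(\si')\,d\si',\qquad [Y]=\sup_{z}\int_{0}^{\bar\si}(w^{k}|Y|)(\si,\phi_{\si}z)\,d\si.$$
Then $\n{\cI Y(\si)}\leq[Y]$. Note that $|Q^{+}(F,G)|+|FA[G]|\leq\n{F}\n{G}\cN w^{-k}$. Splitting time into unit intervals and using \eqref{equ:contraction} and \eqref{equ:N}, we find a constant $C_{1}$, independent of $\bar\si$, such that
\begin{equation}\label{equ:duhamel}
|Y|\leq y(\si)\cN w^{-k}\quad\Longrightarrow\quad\n{\cI Y(\si)}\leq C_{1}\sup_{\si'\leq\si}e^{-\mu(\si-\si')/2}y(\si').
\end{equation}

We will use the equation with an absorption rate $a\geq0$ and a source,
\begin{equation}\label{equ:controlled}
\pa_{\si}H+\cL H+aH=Q(H,H)+Y.
\end{equation}

\begin{lemma}[Local theory]\label{lem:local}
Given $R'>0$ and $\eta_{0}\in(0,\frac12]$, the following hold on $[0,\Delta]$ for all small $\Delta$.
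\begin{enumerate}[$(1)$]
\item For $a=Y=0$ and $H_{0}\in\cK_{R'}$ there is a solution $\cT_{\si}H_{0}\in\cK_{R'+1}$. It satisfies $\n{\cT_{\si}H_{0}-U(\si)H_{0}}\leq C\si^{\mu}$.
\item As long as a solution of \eqref{equ:controlled} stays in $\cK_{R'+1}$, we have $H(\si)\leq U(\si-\si')H(\si')+(\eta_{0}+[Y])w^{-k}$ for $\si'\leq\si$.
\item Two solutions in $\cK_{R'+1}$ with the same $a$ satisfy $\n{H(\si)-H'(\si)}\leq2\n{H(0)-H'(0)}+2[Y-Y']$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{equ:N}, $[Q^{+}(F,G)]+[FA[G]]\lesssim\Delta^{\mu}\sup\n{F}\sup\n{G}$. Absorption only inserts a factor in $[0,1]$ in the Duhamel formula, so (2) and (3) follow. For (1), send $H$ to the solution $H'\geq0$ of $\pa_{\si}H'+\cL H'+A[H]H'=Q^{+}(H,H)$ with datum $H_{0}$. By the same estimate, this is a contraction on $\cK_{R'+1}$-valued functions.
\end{proof}

\subsection{Compactness}
\begin{lemma}\label{lem:compact}
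\begin{enumerate}[$(1)$]
\item Let $|F_{j}(v)|,|G_{j}(v)|\leq C\lra{v}^{-k}$ and $F_{j}\rightharpoonup0$. Then $Q^{+}(F_{j},G_{j})$ and $A[F_{j}]$ tend to zero locally uniformly.
\item Let $|Y_{j}|\leq C\cN w^{-k}$ and $Y_{j}\to0$ locally uniformly on $[0,\bar\si)\times\R^{6}$. Then $[Y_{j}]\to0$.
\item Let $0\leq Y_{j}\leq C\cN w^{-k}$ on $[0,\bar\si]\times\R^{6}$. Suppose that $Y_{j}(\si,X,\cdot)\to0$ locally uniformly for almost every $(\si,X)$. Then
$$\big[\,Q^{+}(\cI Y_{j},w^{-k})+w^{-k}A[\cI Y_{j}]\,\big]\to0.$$
\item In the setting of Lemma $\ref{lem:local}$, let $H_{j}\rightharpoonup H$ in $\cK_{R'}$. Then $\cT_{\si}H_{j}\rightharpoonup\cT_{\si}H$ for each $\si\leq\Delta$. Along a subsequence, $\cT_{\si}H_{j}(X,\cdot)\rightharpoonup\cT_{\si}H(X,\cdot)$ for almost every $(\si,X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $v_{j}$ is bounded, then $F_{j}(v_{j}+\cdot)\rightharpoonup0$. So it suffices to prove convergence at $v=0$. For $A$, this holds because $|v|^{\ga}\lra{v}^{-k}$ is integrable. In polar coordinates, \eqref{equ:carleman} reads
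$$Q^{+}(F,G)(0)=\int_{0}^{\infty}\!\!\int_{0}^{\infty}\mathsf{k}(\rho,\rho')\,\big\langle F(\rho\,\cdot),\mathcal{F}[G(\rho'\cdot)]\big\rangle_{L^{2}(\mathbb{S}^{2})}\,d\rho d\rho',$$
where $0\leq\mathsf{k}\lesssim\rho\rho'(\rho+\rho')^{\ga-1}$ and $\mathcal{F}$ is integration over great circles. The function $\mathsf{k}\lra{\rho}^{-k}\lra{\rho'}^{-k}$ is integrable. Up to a uniformly small error we may therefore restrict $\rho,\rho'$ to a compact subset of $(0,\infty)$, where $\mathsf{k}$ is a Hilbert--Schmidt kernel. The operator $\mathcal{F}$ is compact, because its eigenvalues $2\pi P_{l}(0)$ tend to zero ($P_{l}$ are the Legendre polynomials). The tensor product of two compact operators is compact, which proves (1).

(2) By \eqref{equ:N}, the characteristics with $w(z)\geq M$ contribute $O(M^{-\kappa})$, and the times $\si\geq\bar\si-1/M$ contribute $O(M^{-\mu})$. On the remaining compact set the convergence is uniform.

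(3) Fix $M$. The functions $y_{j}(\si,X)=\sup_{|V|\leq M}Y_{j}$ are locally bounded and tend to zero in $L^{1}_{loc}$. For fixed $X$, the position of $\phi_{\si'-\si}(X,V)$ depends on $V$ through a translation and a dilation of ratio $\simeq\si-\si'$. Use this position as the variable of integration when $\si-\si'\geq\delta$. For $|X|\leq M$ we obtain
$$\int_{|V|\leq M}\cI Y_{j}(\si,X,V)\,dV\lesssim_{M}\delta+\delta^{-3}\n{y_{j}}_{L^{1}([0,\bar\si]\times B_{CM})}.$$
Thus $\cI Y_{j}(\si,X,\cdot)\to0$ in $L^{1}_{loc}$, locally uniformly in $(\si,X)$. Also $\n{\cI Y_{j}}$ is bounded. Apply (1) along arbitrary bounded sequences $(\si_{j},X_{j})$, and then apply (2).

(4) Pass to a subsequence such that $F_{j}(\si)=\cT_{\si}H_{j}$ has a weak limit $F$ in $(\si,z)$. Apply Lemma \ref{lem:averaging}, in the original variables, to a countable dense set of test functions. Along a further subsequence, $F_{j}(\si,X,\cdot)\rightharpoonup F(\si,X,\cdot)$ for almost every $(\si,X)$. By (1), $Q^{+}(F_{j},F_{j})\to Q^{+}(F,F)$ and $A[F_{j}]\to A[F]$ almost everywhere, with local bounds. We pass to the limit in the Duhamel formula at each time. Uniqueness gives $F(\si)=\cT_{\si}H$.
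\end{proof}

Absorption during a short time acts as a multiplication, however strong it is.

\begin{lemma}\label{lem:step}
In the setting of Lemma $\ref{lem:local}$, for each $\ve'>0$ there is $\delta\in(0,\Delta)$ with the following property. Let $H$ solve \eqref{equ:controlled} on $[0,\Delta]$ with values in $\cK_{R'}$. Suppose that $[Y]\leq\delta$, and that $a\leq\delta$ on $[0,\Delta-\delta]\times B_{1/\delta}$. Then
$$\n{H(\Delta)-e^{-D(\Delta)}\cT_{\Delta}H(0)}\leq\ve',\qquad\text{where }D(\si,z)=\int_{0}^{\si}a(\si',\phi_{\si'-\si}z)\,d\si'.$$
\end{lemma}
\begin{proof}
Let $F=\cT_{\si}H(0)$. Then $e^{-D}F$ solves \eqref{equ:controlled} with the same $a$ and the source
$$Y'=e^{-D}Q(F,F)-Q(e^{-D}F,e^{-D}F).$$
Along any sequence with $\delta\to0$, we have $D\to0$ locally uniformly on $[0,\Delta)\times\R^{6}$. By Lemma \ref{lem:compact}(1) the same is true of $Y'$, and so $[Y']\to0$ by Lemma \ref{lem:compact}(2). We conclude by Lemma \ref{lem:local}(3).
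\end{proof}

\section{A Self-similar Subsolution}\label{sec:subsolution}
We construct a profile which the equation in similarity variables strictly increases on its support.

\begin{proposition}\label{prop:subsolution}
There are a solid ellipsoid $\Omega\subset\R^{6}$, with $\phi_{-\si}\Omega\subset\Omega$ for $\si\geq0$, and a smooth $\wt\Phi>0$, such that $\Phi=\wt\Phi\one_{\Omega}$ has the following property. For every small $\Delta>0$ there is $\delta_{\Delta}>0$ with
$$\cT_{\Delta}\Phi\geq\Phi+2\delta_{\Delta}\quad\text{on }\Omega.$$
\end{proposition}

Let $\sm=e^{-|v|^{2}}$ and
$$L\vp=\frac{Q(\sm,\sm\vp)+Q(\sm\vp,\sm)}{\sm}=\iint\big(\vp(v^{*})+\vp(u^{*})-\vp(v)-\vp(u)\big)\sm(u)B\,d\omega du.$$
The next lemma measures the efficiency of evaporation. We prove it at the end of the section.

\begin{lemma}\label{lem:corrector}
There is $\vp\in C_{c}^{\infty}(\R^{3})$ with $L\vp+|v|^{2}\geq\frac43$ on $\R^{3}$.
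\end{lemma}

\begin{proof}[\textbf{Proof of Proposition $\ref{prop:subsolution}$}]
Put $\mathfrak{h}=1+\be/2$, $\xi=V+\mathfrak{h}X$ and $q=|\xi|^{2}+\mathfrak{h}(\mathfrak{h}-1)|X|^{2}$. Along characteristics, $\dot X=\xi+\frac{\be}{2}X$ and $\dot\xi=(\be+\mathfrak{h})\xi-\mathfrak{h}(\mathfrak{h}-1)X$. The cross terms in $\dot q$ cancel, and
$$\dot q=(3\be+2)|\xi|^{2}+c_{0}|X|^{2},\qquad c_{0}=\be\mathfrak{h}(\mathfrak{h}-1)>0.$$
The local Maxwellian $M=e^{-q}$ satisfies $Q(M,M)=0$ and $\cL M=(\al-\dot q)M$.

Choose $\chi\in C_{c}^{\infty}(\R^{3};[0,1])$ with $\chi(X)=1$ where $c_{0}|X|^{2}\leq\al+1$. Set
$$G=(3\be+2)\chi(X)\sm(\xi)\vp(\xi),\qquad\wt\Phi=KM+G.$$
Then
$$Q(\wt\Phi,\wt\Phi)-\cL\wt\Phi=KM\Big\{(3\be+2)\big(\chi L\vp(\xi)+|\xi|^{2}\big)+c_{0}|X|^{2}-\al\Big\}+Q(G,G)-\cL G.$$
We have $\chi L\vp+|\xi|^{2}\geq\frac43\chi$ and $\frac43(3\be+2)\geq\al+1$. So the expression in braces is at least $1$. The functions $G$ and $Q(G,G)-\cL G$ are bounded and compactly supported. We can thus fix $K$ so large that
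$$\wt\Phi>0,\qquad Q(\wt\Phi,\wt\Phi)-\cL\wt\Phi\geq M.$$

Since $A[\wt\Phi]\lesssim\lra{\xi}$, there is $q_{0}$ such that $G=0$ and $\dot q-\al-A[\wt\Phi]\geq1$ on $\{q\geq q_{0}\}$. Let $\Omega=\{q\leq q_{1}\}$ with $q_{1}>q_{0}$. It is backward invariant because $\dot q\geq0$. On $\{q_{0}\leq q\leq q_{1}\}$ we discard the gain term and get $Q(\Phi,\Phi)-\cL\wt\Phi\geq\wt\Phi$. On $\{q\leq q_{0}\}$ we have $Q(\Phi,\Phi)\to Q(\wt\Phi,\wt\Phi)$ uniformly as $q_{1}\to\infty$. Hence, for a large $q_{1}$ and some $c>0$,
$$Q(\Phi,\Phi)-\cL\wt\Phi\geq2c\quad\text{on }\Omega.$$

Let $\Psi(\si)=\cT_{\si}\Phi$, and let $\si\to0$. By Lemma \ref{lem:local}(1) and backward invariance, $\Psi(\si)\to\Phi$ uniformly on $\Omega$. Each $V$-section of $\pa\Omega$ is a null set, so also $\Psi(\si,X,\cdot)-\Phi(X,\cdot)\to0$ in $L^{1}_{loc}$, locally uniformly in $X$. By Lemma \ref{lem:compact}(1), $Q(\Psi,\Psi)\to Q(\Phi,\Phi)$ uniformly on $\Omega$. For small $\Delta$ we obtain, on $\Omega$,
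\[
\Psi(\Delta)-\Phi=\cI\big(Q(\Psi,\Psi)-\cL\wt\Phi\big)(\Delta)\geq c\,\Delta e^{-\al\Delta}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Lemma $\ref{lem:corrector}$}]
Each $L\vp$ is continuous and $O(\lra{v}^{\ga})$. The functions $\lra{v}^{-2}(L\vp+|v|^{2}-\frac43)$ therefore form an affine subspace of $C(\R^{3}\cup\{\infty\})$, and they all equal $1$ at infinity. Suppose that none is strictly positive. By the Hahn--Banach theorem, some non-zero positive measure gives all of them a non-positive integral. It cannot be concentrated at infinity. Restricting it to $\R^{3}$ and multiplying by $\lra{v}^{-2}$, we get a positive measure $g\neq0$ with
\begin{equation}\label{equ:dual}
\int L\vp\,dg=0\ \text{ for all }\vp\in C_{c}(\R^{3}),\qquad\int|v|^{2}dg\leq\frac43\int dg<\infty.
\end{equation}

First, $g$ has moments of all orders, by a Povzner-type argument. For large $E$ let $\psi(y)=\min(y,E)$ and $\mathsf{d}(y,y')=\psi(y)+\psi(y')-\psi(y+y')\geq0$. Testing with $\psi(|v|^{2})-E$ and using energy conservation gives
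$$\iiint\mathsf{d}(|v^{*}|^{2},|u^{*}|^{2})\sm(u)B\,d\omega du\,dg(v)=\iiint\mathsf{d}(|v|^{2},|u|^{2})\sm(u)B\,d\omega du\,dg(v).$$
On the right, $\mathsf{d}\leq|u|^{2}\one_{|v|^{2}+|u|^{2}>E}$. On the left, keep only $|v|^{2}\geq2E$, $|u|\leq1$, and deflection angles away from $0$ and $\pi$. There $\mathsf{d}=\min(E,|v^{*}|^{2},|u^{*}|^{2})\gtrsim E$. So $\mathsf{t}(E)=\int_{|v|^{2}\geq E}|v|^{\ga}dg$ satisfies
$$E\,\mathsf{t}(2E)\lesssim\mathsf{t}(E/2)+e^{-E/4}.$$
By iteration, $\mathsf{t}$ decays faster than every power.

Second, $g$ has a density of at most polynomial growth. Indeed, \eqref{equ:dual} says that $gA[\sm]+\sm A[g]=2Q^{+}(g,\sm)$. By \eqref{equ:carleman}, the right side has a density bounded by $C(1+|\cdot|^{-\zeta})*g$. Hence
$$g\lesssim\lra{v}^{3}\big(1+(|\cdot|^{-\zeta}\one_{B_{1}})*g\big).$$
Since $\zeta<3$, a finite convolution power of this kernel is bounded. The claim follows by iterating the inequality. Consequently $A[g]$ also grows at most polynomially.

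Third, we identify $g$. Let $P=g/\sm$ and $F=\sm+\ve g$ with $0<\ve\leq1$. Then $Q(F,F)=\ve^{2}Q(g,g)$ and $0\leq\log(1+\ve P)\lesssim\lra{v}^{2}$. The first two steps justify the entropy identity and dominated convergence in
\begin{multline*}
\frac14\iiint\big(F(v^{*})F(u^{*})-F(v)F(u)\big)\log\frac{F(v^{*})F(u^{*})}{F(v)F(u)}\,B\,d\omega dudv\\
=-\int Q(F,F)\log(1+\ve P)\,dv\leq\ve^{2}\int gA[g]\log(1+\ve P)\,dv=o(\ve^{2}).
\end{multline*}
Divide by $\ve^{2}$. By Fatou's lemma, $P(v^{*})+P(u^{*})=P(v)+P(u)$ for almost every collision with $B>0$. Thus, for almost every center $v_{0}$ and radius $\rho$, the function $P(v_{0}+\rho\omega)+P(v_{0}-\rho\omega)$ is fixed by spherical convolution with $b$. It is constant by the Funk--Hecke formula, since Legendre polynomials of positive degree have modulus less than $1$ on $(-1,1)$.

By Lemma \ref{lem:invariants}, $P=a_{0}+a\cdot v+a_{4}|v|^{2}$. We have $a_{4}\geq0$ because $P\geq0$. Then
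$$\int\big(|v|^{2}-\tfrac32\big)\,dg=a_{4}\int\big(|v|^{2}-\tfrac32\big)^{2}\sm\,dv\geq0,$$
which contradicts \eqref{equ:dual}.
\end{proof}

\section{Cutting Phase Space by Absorption}\label{sec:cut}
A fast beam removes slow particles at a rate that is nearly independent of their velocity and nearly constant along the beam. For an open interval $I$, we therefore call a finite sum
\begin{equation}\label{equ:absorber}
a(t,x)=\sum_{j}\psi_{j}(t,x_{1}+\epsilon_{j}x_{3},x_{2}),\qquad|\epsilon_{j}|<1,\quad0\leq\psi_{j}\in C_{c}^{\infty}(I\times\R^{2}),
\end{equation}
an \emph{absorber} on $I$. Its \emph{dose} is $D(x,v)=\int a(t,x+tv)\,dt$. Squares and cubes have sides parallel to the axes.

\begin{proposition}\label{prop:cut}
Let $\sC\subset\cB$ be cubes in $\R^{6}$, let $I$ be an open interval, and let $\ve>0$. There is an absorber on $I$ such that, outside a set of measure $\ve$, its dose is at least $1/\ve$ on $\sC$ and vanishes on $\cB\setminus\sC$.
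\end{proposition}

For a compact $Z\subset I\times\R^{2}$, let
$$\Sigma(Z)=\{(y,\xi)\in\R^{2}\times\R^{2}:(t,y+t\xi)\in Z\text{ for some }t\}$$
be the set of lines meeting $Z$. As closed neighborhoods of $Z$ shrink to $Z$, their sets $\Sigma$ decrease to $\Sigma(Z)$. The following is an approximate form of Falconer's theorem on prescribed projections \cite{Fal}. We include a proof.

\begin{lemma}\label{lem:sundial}
Every measurable subset of $\R^{4}$ is a limit, locally in measure, of sets $\Sigma(Z)$, where $Z$ is a finite union of sets $\{t\}\times\mathsf{S}$ with $t\in I$ and $\mathsf{S}$ a closed square.
\end{lemma}
\begin{proof}
We first build a Venetian blind. Given $\ve\in(0,1)$, we claim that there is a piecewise affine $\vp:[0,1]\to(-\ve,\ve)$, with finitely many jumps, all upward, such that
\begin{equation}\label{equ:blind}
\big|\{x-\xi_{1}\vp(x):0\leq x\leq1\}\big|<\ve\qquad\text{for }-1/\ve\leq\xi_{1}\leq-\ve.
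\end{equation}
Cover $[-1/\ve,-\ve]$ by compact intervals $I_{1},\dots,I_{n}$ and choose $0<K_{1}<\dots<K_{n}$ so that $|1+\xi_{1}K_{j}|<\ve$ on $I_{j}$. Start with $\vp_{0}=0$. To get $\vp_{j}$, subdivide the pieces of $\vp_{j-1}$ into short intervals. On each of them, take the affine function of slope $-K_{j}$ that agrees with $\vp_{j-1}$ at the left endpoint. All jumps are upward, and $\vp_{j}-\vp_{j-1}$ is as small as we wish. For $\xi_{1}\in I_{j}$, the range of $x-\xi_{1}\vp_{j}(x)$ consists of a fixed number of intervals of total length at most $|1+\xi_{1}K_{j}|$. If the later changes are small enough, $\vp=\vp_{n}$ satisfies \eqref{equ:blind}.

Let $\mathcal{R}$ be the class of limits in the statement. It is closed under limits and countable unions. It contains $\Sigma(Z)$ for every compact $Z\subset I\times\R^{2}$. To see this, place squares of side $2\delta$ at the points of a finite $\delta/(1+M)$-net of $Z$. They meet every line of $\Sigma(Z)$ with $|\xi|\leq M$, and they lie within $2\delta$ of $Z$.

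Next, $\mathcal{R}$ is stable under intersection with a half-space $\{\pm\xi_{i}\geq c\}$. It suffices to intersect $\Sigma(\{t\}\times\mathsf{S})$. After an affine change of variables, we may assume that $t=0$, that $\mathsf{S}=[0,1]^{2}$, and that the half-space is $\{\xi_{1}\geq0\}$. Let $Z_{\ve}$ be the closure of $\{(\vp(x_{1}),x):x\in\mathsf{S}\}$. The $\xi$-section of $\Sigma(Z_{\ve})$ is the closure of $\{x-\vp(x_{1})\xi:x\in\mathsf{S}\}$, and it lies within $\ve|\xi|$ of $\mathsf{S}$. If $\xi_{1}<0$, its area tends to zero by \eqref{equ:blind}. If $\xi_{1}\geq0$, then $x_{1}-\xi_{1}\vp(x_{1})$ has only downward jumps, so it takes every value in $[\ve|\xi|,1-\ve|\xi|]$. The section then contains $[\ve|\xi|,1-\ve|\xi|]^{2}$. Thus $\Sigma(Z_{\ve})$ converges to the required intersection.

It follows that, for a fixed $t_{0}\in I$, the class $\mathcal{R}$ contains $\{y+t_{0}\xi\in\mathsf{S},\ \xi\in\mathsf{S}'\}$ for all squares $\mathsf{S},\mathsf{S}'$. Hence it contains all open sets, and then all measurable sets.
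\end{proof}

\begin{proof}[\textbf{Proof of Proposition $\ref{prop:cut}$}]
Write $z_{i}=(x_{i},v_{i})$ and $\sC=\{(z_{1},z_{3})\in E,\ z_{2}\in E'\}$. Apply Lemma \ref{lem:sundial} to $E$, with $(y,\xi)=(z_{1},z_{3})$ and the parameter interval $(-1,1)$. Within $\cB$, and up to small measure, $\sC$ is a finite union of sets
$$\{z_{1}+\epsilon_{j}z_{3}\in\mathsf{S}_{j},\ z_{2}\in E'\}=\{(\pi_{j}x,\pi_{j}v)\in E_{j}\},\qquad\pi_{j}x=(x_{1}+\epsilon_{j}x_{3},x_{2}),$$
with $E_{j}\subset\R^{4}$. Apply the lemma again, now with the time interval $I$, to approximate each $E_{j}$ by some $\Sigma(Z_{j})$. Let $\psi_{j}$ be a large multiple of a bump function that is positive on $Z_{j}$ and supported in a small neighborhood of it.
\end{proof}

\section{Tracking the Subsolution}\label{sec:tracking}
We now show that it is enough to control the mass in finitely many cubes at each step. With $C_{1}$ from \eqref{equ:duhamel}, set
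$$P=\n{\Phi}+1,\qquad\Theta(y)=y+C_{1}(y+C_{1}P^{2})^{2}+2,\qquad R=\Theta(P),\qquad R'=\Theta(R),$$
and $\eta_{0}=\min\big(\frac12,\frac{1}{8|\Omega|}\int\Phi\big)$. Fix $\Delta\leq1$ for which Lemma \ref{lem:local} and Proposition \ref{prop:subsolution} hold, and write $\cT=\cT_{\Delta}$. Let $\mathsf{c}=\Phi/\cT\Phi$ on $\Omega$ and $\mathsf{c}=0$ elsewhere. Then
$$0\leq\mathsf{c}\leq1,\qquad\mathsf{c}\,\cT\Phi=\Phi.$$

A \emph{grid} $\cG$ is a partition of a cube of $\R^{6}$ into equal cubes, and $|F|_{\cG}=\max_{\sC\in\cG}|\int_{\sC}F|$. Given an integer $J$ and states $H_{0},H_{1},\dots\in\cK_{R'}$, define the targets
$$\Gamma_{n}=\Phi\ \text{ if }J\mid n,\qquad\Gamma_{n}=\mathsf{c}\,\cT H_{n-1}\ \text{ if }J\nmid n.$$

\begin{proposition}\label{prop:tracking}
There are $J\geq1$, $\ve\in(0,1)$ and grids $\cG_{n}$, depending only on whether $J\mid n$, with the following property. Suppose that $H_{0},\dots,H_{n}\in\cK_{R'}$, $\n{H_{0}}\leq P$, and
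\begin{equation}\label{equ:chain}
|H_{j}-\Gamma_{j}|_{\cG_{j}}\leq\ve\quad(0\leq j\leq n),\qquad H_{j}\leq\cT H_{j-1}+\ve w^{-k}\quad(1\leq j\leq n).
\end{equation}
Then $\n{H_{n}}\leq R$, $\int_{\Omega}H_{n}\geq\frac12\int\Phi$, and
\begin{equation}\label{equ:surplus}
\int_{\sC}\cT H_{n}\geq\int_{\sC}\Gamma_{n+1}\qquad\text{for all }\sC\in\cG_{n+1}.
\end{equation}
\end{proposition}

By \eqref{equ:surplus}, the next target can always be met by removing mass. The proof uses an upper and a lower pointwise bound. Let $d$ be a metric for the weak topology on $\cK_{R'+1}$. To a sequence of states we associate the trajectory $H(\si)=\cT_{\si-j\Delta}H_{j}$ for $j\Delta\leq\si<(j+1)\Delta$. Let $\Psi$ be the trajectory of the constant sequence $\Phi$, so that $\n{\Psi(\si)}\leq P$.

\begin{lemma}[Upper bound]\label{lem:upper}
For each $J$ there is $\ve_{J}>0$ with the following property. Let $1\leq n\leq J$ and $H_{0},\dots,H_{n-1}\in\cK_{R'}$. Suppose that $d(H_{j},\Phi)\leq\ve_{J}$ for $0\leq j<n$, and $H_{j}\leq\cT H_{j-1}+\ve_{J}w^{-k}$ for $1\leq j<n$. Then
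$$\n{\cT H_{n-1}}\leq\Theta\big(e^{-\mu n\Delta/4}\n{H_{0}}\big)-1.$$
\end{lemma}
\begin{proof}
Consider a sequence of such families, with $n$ fixed and tolerance tending to zero. Discarding the loss term gives
\begin{equation}\label{equ:gain only}
H\leq UH_{0}+\cI Q^{+}(H,H)+o(1)w^{-k}\qquad\text{on }[0,n\Delta).
\end{equation}
By Lemma \ref{lem:compact}(4) and (1), the source $Y=|Q^{+}(H-\Psi,H+\Psi)|$ satisfies the hypothesis of Lemma \ref{lem:compact}(3) along a subsequence. We have
$$H\leq\wt H+\cI Y+o(1)w^{-k},\qquad\wt H=UH_{0}+\cI Q^{+}(\Psi,\Psi),$$
and $\n{\wt H(\si)}\leq e^{-\mu\si}\n{H_{0}}+C_{1}P^{2}$. Insert this bound for $H$ into the right side of \eqref{equ:gain only}. By Lemma \ref{lem:compact}(3), the terms containing $\cI Y$ tend to zero in norm. Hence
$$H\leq UH_{0}+\cI Q^{+}(\wt H,\wt H)+o(1)w^{-k}.$$
Now \eqref{equ:contraction} and \eqref{equ:duhamel} give $\n{\cT H_{n-1}}\leq\Theta(e^{-\mu n\Delta/4}\n{H_{0}})-2+o(1)$. So no sequence of counterexamples exists.
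\end{proof}

We decrease $\ve_{J}$ so that $d(H,\Phi)\leq\ve_{J}$ implies $\int_{\Omega}H\geq\frac12\int\Phi$.

\begin{lemma}[Lower bound]\label{lem:lower}
For every large $J$ there is $\ve_{*}>0$ with the following property. If $H_{0}\in\cK_{R}$ and $d(H_{0},\Phi)\leq\ve_{*}$, then the iterates $\bar H_{j}=(\mathsf{c}\,\cT)^{j}H_{0}$ satisfy
$$\bar H_{j}\in\cK_{R'},\quad d(\bar H_{j},\Phi)\leq\tfrac12\ve_{J}\quad(0\leq j<J),\qquad\cT\bar H_{J-1}\geq\Phi+\delta_{\Delta}\one_{\Omega}.$$
\end{lemma}
\begin{proof}
Consider a sequence of data $H_{0}\rightharpoonup\Phi$ in $\cK_{R}$. By induction on $j<J$, using Lemma \ref{lem:upper} and Lemma \ref{lem:compact}(4), the iterates eventually lie in $\cK_{R'}$ and converge weakly to $\Phi$.

Let $H$ be their trajectory and $F=H-\Psi$. At each time $j\Delta$, the function $F$ is multiplied by $\mathsf{c}$. In between,
$$\pa_{\si}F+\cL F+A[H]F=Q^{+}(F,H+\Psi)-\Psi A[F].$$
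Therefore
\begin{equation}\label{equ:difference}
|F|\leq U|F(0)|+\cI Y,\qquad Y=|Q^{+}(F,H+\Psi)|+\Psi|A[F]|.
\end{equation}
As before, Lemma \ref{lem:compact}(3) applies to $Y$ along a subsequence. We have $Y\lesssim Q^{+}(|F|,w^{-k})+w^{-k}A[|F|]$, and we insert \eqref{equ:difference} here. The terms containing $\cI Y$ contribute $o(1)$ to $\n{F}$, and the others are estimated by \eqref{equ:contraction} and \eqref{equ:duhamel}. This gives
$$\n{\cT\bar H_{J-1}-\cT\Phi}\leq Ce^{-\mu J\Delta/2}+o(1),$$
with $C$ independent of $J$. Take $J$ so large that $Ce^{-\mu J\Delta/2}<\delta_{\Delta}$, and use Proposition \ref{prop:subsolution}.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition $\ref{prop:tracking}$}]
Fix $J$ as in Lemma \ref{lem:lower}, with $e^{-\mu J\Delta/4}R\leq P$. On $\cK_{R'+1}$, the condition $|F-G|_{\cG}\leq\ve$ makes $d(F,G)$ as small as we wish, once $\cG$ is large and fine and $\ve$ is small. Choose the grid for $J\mid n$, and $\ve\leq\ve_{J}$, so that it implies $d(F,G)\leq\ve_{*}$.

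The maps $\cT$ and $\mathsf{c}\,\cT$ are uniformly continuous on the compact space $(\cK_{R'},d)$. Suppose that $J\mid n_{0}$, $j<J$, and that $H_{n_{0}},\dots,H_{n_{0}+j}\in\cK_{R}$ obey \eqref{equ:chain}. If the second grid is large and fine enough, and $\ve$ is decreased, then $H_{n_{0}+j}$ is as close as we wish to $(\mathsf{c}\,\cT)^{j}H_{n_{0}}$. By Lemma \ref{lem:lower}, we can arrange that $d(H_{n_{0}+j},\Phi)\leq\ve_{J}$. We can also arrange \eqref{equ:surplus} for $n=n_{0}+J-1$. Indeed, each of the finitely many cubes with $|\sC\cap\Omega|>0$ has the margin $\delta_{\Delta}|\sC\cap\Omega|$, and the other cubes have target zero. If $J\nmid n+1$, then \eqref{equ:surplus} holds because $\mathsf{c}\leq1$.

It remains to show that $H_{n}\in\cK_{R}$, which we do by induction. If $H_{0},\dots,H_{n-1}\in\cK_{R}$, they lie within $\ve_{J}$ of $\Phi$. Apply Lemma \ref{lem:upper} to the last $\min(n,J)$ of them. It gives $\n{\cT H_{n-1}}\leq\Theta(P)-1=R-1$, and so $\n{H_{n}}\leq R$.
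\end{proof}

\section{Construction and Estimates of the Beams}\label{sec:beams}
Let $\cB$ be a cube containing both grids, and put
$$\ve'=\frac{\ve}{(R'+2)(|\cB|+1)}.$$
Take $\delta$ from Lemma \ref{lem:step}. By Proposition \ref{prop:cut}, each cube $\sC$ of either grid has an absorber $a_{\sC}$ on $(-\delta,0)$, with dose $D_{\sC}$, such that
\begin{equation}\label{equ:dose}
D_{\sC}\geq1/\ve'\ \text{ on }\sC\setminus\mathcal{E},\qquad D_{\sC}=0\ \text{ on }\cB\setminus(\sC\cup\mathcal{E}).
\end{equation}
Here $\mathcal{E}$ is a single set of measure at most $\ve'$. The same finite family of absorbers will serve at every scale.

For $T\leq1$ and $n\geq0$, set
$$\tau_{n}=Te^{-n\Delta},\qquad t_{n}=T-\tau_{n},\qquad\ell_{n}=\tau_{n}^{1+\be},\qquad S_{n}=\tau_{n}^{-\nu}\geq1.$$
On the $n$th step $[t_{n-1},t_{n}]$ we use the variables $t'=(t-t_{n})/\tau_{n}$, $x'=x/\ell_{n}$ and $v'=v/\tau_{n}^{\be}$. At $t'=0$ we have $(x',v')=(X,V)$.

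Let $\eta\in(0,\frac12)$. For each summand $\psi(t,x_{1}+\epsilon x_{3},x_{2})$ of $a_{\sC}$, choose a smooth $\chi\geq0$, supported within $\eta$ of $(-\epsilon,0,1)$, with $\int|u|^{\ga}\chi(u)\,du=1$. Writing $x_{\perp}=(x_{1},x_{2})$, form the function
\begin{equation}\label{equ:beam}
\frac{1}{\tau_{n}S_{n}^{3+\ga}}\,\chi\Big(\frac{v}{S_{n}}\Big)\,\psi\Big(\frac{t-t_{n}-x_{3}/v_{3}}{\tau_{n}},\frac{x_{\perp}-x_{3}v_{\perp}/v_{3}}{\ell_{n}}\Big).
\end{equation}
It is a smooth solution of the free transport equation, compactly supported at each time. Let $g_{n,\sC}$ be the sum of these functions over the summands. For strengths $\la_{n,\sC}\in[0,1]$, define
$$g^{\la}=\sum_{n\geq1}\sum_{\sC\in\cG_{n}}\la_{n,\sC}\,g_{n,\sC},\qquad g_{n}=\sum_{\sC\in\cG_{n}}g_{n,\sC}.$$
There is a compact $I'\subset(-\delta,0)$ such that, on the support of $g_{n}$,
\begin{equation}\label{equ:support}
\tfrac12S_{n}\leq|v|\leq2S_{n},\qquad|x-(t-t_{\circ})v|\leq C\ell_{n}\quad\text{for some }t_{\circ}\in t_{n}+\tau_{n}I'.
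\end{equation}

\begin{lemma}\label{lem:realize}
On the $n$th step, for $(x',v')$ in a bounded set,
$$\tau_{n}A[g^{\la}]-\sum_{\sC\in\cG_{n}}\la_{n,\sC}\,a_{\sC}(t',x')\to0\qquad\text{as }\eta,T\to0,$$
uniformly in $(t',x',v')$, $n$ and $\la$.
\end{lemma}
\begin{proof}
For $j\neq n$, the distance from $t_{j}+\tau_{j}I'$ to the $n$th step is $\gtrsim\tau_{j}+\tau_{n}$. For small $T$ this is much larger than $\ell_{j}+\ell_{n}$. By \eqref{equ:support}, $g_{j}$ then vanishes at the positions considered. The contribution of \eqref{equ:beam} is
$$\int\Big|u-\frac{\tau_{n}^{\be}v'}{S_{n}}\Big|^{\ga}\chi(u)\,\psi\Big(t'-\frac{\tau_{n}^{\be}x_{3}'}{S_{n}u_{3}},\ x_{\perp}'-\frac{x_{3}'u_{\perp}}{u_{3}}\Big)du.$$
It converges uniformly to $\psi(t',x_{1}'+\epsilon x_{3}',x_{2}')$.
\end{proof}

We next show that all other effects of the beams are small. Constants may now depend on the absorbers and on $\eta$, but not on $n$, $\la$ or $T$. In the original variables, the function $w^{-k}$ becomes
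$$\cW=\tau^{-\al}w^{-k}\simeq\tau^{-\mu}W_{r},\qquad r=\tau^{\be}+|x|^{\be'}.$$
Let $\Lambda=(1+|v|^{2}+|x-tv|^{2})^{N}$ and $\hat g=\Lambda\sum_{n}g_{n}$.

\begin{proposition}\label{prop:beams}
If $\be$ is large enough in terms of $\ga,p,s,N,\nu$, then the following hold.
\begin{enumerate}[$(1)$]
\item Along every line $t\mapsto(x+tv,v)$, we have $\int_{0}^{T}\cW^{-1}Q^{+}(\hat g,\hat g+\cW)\,dt\leq CT$.
\item Along every such line with $|v|\geq\frac12$, we have $\int_{0}^{T}A[\hat g+\cW]\,dt\leq CT^{\be\kappa}$.
\item The series $\sum_{n,\sC}\big(\sup_{t\leq T}\n{\Lambda g_{n,\sC}}_{L^{1}\cap L^{p}}+\n{\lra{v}^{N}g_{n,\sC}(0)}_{L_{v}^{2}H_{x}^{s}}\big)$ converges.
\item For $T'<T$, the functions $\int\hat g\,dv$ and $\lra{v}^{-\ga_{+}}A[\hat g]$ are bounded for $t\leq T'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a quantity \emph{negligible} if it is at most $C\tau_{n}^{\delta_{0}\be-C_{0}}$, where $\delta_{0}>0$ and $C_{0}$ depend only on $\ga,p,s,N,\nu$. Finitely many such bounds will occur. We fix $\be$ so that all their exponents are at least $1$. The sum over $n$ of a negligible quantity is then $O(T)$.

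Write $S=S_{n}$. By \eqref{equ:support}, $g_{n}(t,x,\cdot)\lesssim\tau_{n}^{-1}\one_{E}$, where $E=E(t,x)$ lies in $\{S/2\leq|v|\leq2S\}$ and in the double cone $|x\wedge v|\leq C\ell_{n}|v|$. We take $E$ empty unless
\begin{equation}\label{equ:E}
|x|\leq CS\qquad\text{and}\qquad\tau\leq C(|x|+\tau_{n}).
\end{equation}
Put $\delta_{1}=2(1-\zeta/3)\in(0,1)$ and $\vartheta=\min(1,\ell_{n}/|x|)^{\delta_{1}}$. Since $|E|\lesssim S^{3}\min(1,\ell_{n}/|x|)^{2}$, we have
\begin{equation}\label{equ:thin}
|E|\lesssim S^{3}\vartheta,\qquad\int_{E}|v-v^{*}|^{-\zeta}dv^{*}\lesssim|E|^{1-\zeta/3}\lesssim S\vartheta,\qquad A[\one_{E}]\lesssim S^{4}\lra{v}^{\ga_{+}}\vartheta.
\end{equation}
The main claim is that the line integrals
\begin{equation}\label{equ:claim}
\int_{0}^{T}\frac{Q^{+}(\one_{E},W_{r})}{W_{r}}\,dt\qquad\text{and, if }|v|\geq\tfrac12,\qquad\int_{0}^{T}A[\one_{E}]\,dt
\end{equation}
are negligible. Let $\rho=\ell_{n}^{\delta_{1}/6}\leq1$.

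\textbf{Case A. $|x|\geq\rho$.}
Here $\rho\leq r\lesssim S$. We use \eqref{equ:carleman} with $v^{*}\in E$. If $|v|\geq8S$, then $|u^{*}|\geq|v|/2$ and $|v^{*}-u^{*}|\geq|u^{*}|/2$. The integral over the plane is $O(|v|^{1+\ga-k})$, and so $Q^{+}(\one_{E},W_{r})\lesssim|E||v|^{\ga}W_{r}$. If $|v|\leq8S$, then $W_{r}^{-1}\lesssim S^{4}$, and the integral over the plane is at most a constant times
$$\rho^{-k}\int_{0}^{CS}(|v-v^{*}|+y)^{\ga}dy+S^{1+\ga-k}\lesssim\rho^{-4}S^{3}|v-v^{*}|^{1-\zeta}.$$
By \eqref{equ:thin}, both integrands in \eqref{equ:claim} are $\lesssim S^{8}\lra{v}\rho^{-4}(\ell_{n}/\rho)^{\delta_{1}}\leq S^{8}\lra{v}\rho$. The line spends a time $\lesssim S/\lra{v}$ in $\{|x|\leq CS\}$. So this case contributes $O(S^{9}\rho)$.

\textbf{Case B. $|x|\leq\rho$.}
The line spends a time $\mathsf{t}\leq\min(1,2\rho/|v|)$ in this region. By \eqref{equ:thin}, the second integral in \eqref{equ:claim} receives $O(S^{4}\rho)$. For the first, note that $r\leq2$. Lemma \ref{lem:dyadic} gives
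$$Q^{+}(\one_{E},W_{r})\lesssim S^{1+\ga}\one_{|v|\leq4S}\sum_{r\leq R_{1}\leq2S}\frac{R_{1}^{3-k}}{R_{1}+|v|}+S^{3}(S+|v|)^{\ga-k}.$$
Let $\delta_{2}=\min(\mu,3+\ga)<k$, and recall that $\varrho=r+|v|$. For $R_{1}\leq\varrho$ we use \eqref{equ:dyadic sum}. For $R_{1}>\varrho$ we use $R_{1}^{2-k}\leq\varrho^{\delta_{2}-k}R_{1}^{2-\delta_{2}}$. In the last term we use $\varrho\lesssim S+|v|$ and $\lra{v}\lesssim\varrho/r$. The result is
$$W_{r}^{-1}Q^{+}(\one_{E},W_{r})\lesssim S^{4}\varrho^{\delta_{2}}(\varrho/r)^{\theta}.$$
Let $t_{*}$ be the time of closest approach to the origin. Then $r\geq|x|\geq|v||t-t_{*}|$, so $\varrho/r\leq1+|t-t_{*}|^{-1}$. By \eqref{equ:E}, $r\lesssim\rho^{1/2}+\tau_{n}^{\be}$. Since $\delta_{2}\leq\mu$, the contribution is at most a constant times
$$S^{4}\big(\rho^{1/2}+\tau_{n}^{\be}+|v|\big)^{\delta_{2}}\mathsf{t}^{\mu}\lesssim S^{4}\big(\rho^{1/2}+\tau_{n}^{\be}\big)^{\delta_{2}}.$$
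This proves the claim.

We have $\Lambda g_{n}\lesssim S^{2N}\tau_{n}^{-1}\one_{E}$. Where $E$ is not empty, we also have
$$\Lambda\sum_{j\leq n}g_{j}\lesssim S^{2N+4}\tau_{n}^{-1}W_{r}\lesssim S^{2N+4}\tau_{n}^{-1}\cW.$$
So (1) follows from the claim and the symmetry of $Q^{+}$. The claim also gives the part of (2) containing $\hat g$. For the other part, $A[\cW]\,dt=A[w^{-k}]\,d\si$, and $w\geq\frac12e^{\be\si}$ when $|v|\geq\frac12$. Summing \eqref{equ:N} over unit intervals gives $CT^{\be\kappa}$.

At each time, the support of $g_{n,\sC}$ has measure $\lesssim S^{4}\ell_{n}^{2}$, and $|g_{n,\sC}|+\ell_{n}|\nabla_{x}g_{n,\sC}|\lesssim\tau_{n}^{-1}$. By interpolation, the terms of the series in (3) are $\lesssim\tau_{n}^{-1}S^{2N+4}(\ell_{n}^{2/p}+\ell_{n}^{1-s})$, which is negligible. Finally, if $t\leq T'$ and $n$ is large, then \eqref{equ:E} forces $|x|\gtrsim T-T'$. So (4) follows from \eqref{equ:thin}.
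\end{proof}

\section{Uniqueness of Admissible Solutions}\label{sec:uniqueness}
The following weak-strong estimate is in the spirit of Lions \cite{Lio}. It gives uniqueness, and it also lets us pass from finitely many beams to infinitely many. Write $\n{f}_{L^{1}_{2}}=\iint\lra{v}^{2}|f|\,dxdv$.

\begin{lemma}\label{lem:uniqueness}
Let $f\in L^{\infty}(0,T';L^{1}_{2})$ be a mild solution with $f_{0}\in L^{1}_{2}$ and $A[\lra{\cdot}^{2}f]\leq C_{*}\lra{v}^{2}$. Then $f$ conserves mass and energy. Moreover, every admissible solution $\wt f$ on $[0,T']$ satisfies
$$\n{f(t)-\wt f(t)}_{L^{1}_{2}}\leq3e^{2C_{*}t}\n{f_{0}-\wt f_{0}}_{L^{1}_{2}}.$$
\end{lemma}
\begin{proof}
For any $F\geq0$ we have
\begin{equation}\label{equ:balance}
\int\lra{v}^{2}Q^{+}(F,F)\,dv=\int\lra{v}^{2}FA[F]\,dv=\int FA[\lra{\cdot}^{2}F]\,dv.
\end{equation}
So the gain and loss terms of $f$ lie in $L^{1}_{t}L^{1}_{2}$, and the conservation laws follow.

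Let $\psi=(f-\wt f)_{+}$ and $\underline f=f-\psi=\min(f,\wt f)$. Along almost every line,
$$(\pa_{t}+v\cdot\nabla_{x})\psi\leq Q^{+}(f,f)-Q^{+}(\underline f,\underline f)-\psi A[f]+\underline fA[(\wt f-f)_{+}].$$
Integrate against $\lra{v}^{2}$. By \eqref{equ:balance}, the two gain terms contribute $\iint\lra{v}^{2}(\psi A[f]+\underline fA[\psi])$. The terms $\psi A[f]$ cancel, and hence
$$\n{\psi(t)}_{L^{1}_{2}}-\n{\psi(0)}_{L^{1}_{2}}\leq\int_{0}^{t}\iint\lra{v}^{2}fA[|f-\wt f|]\leq C_{*}\int_{0}^{t}\n{f-\wt f}_{L^{1}_{2}}.$$
Since $|f-\wt f|=2\psi+\wt f-f$, admissibility gives $\n{f-\wt f}_{L^{1}_{2}}\leq2\n{\psi}_{L^{1}_{2}}+\n{f_{0}-\wt f_{0}}_{L^{1}_{2}}$. We conclude by Gronwall's inequality.
\end{proof}

\section{Proof of the Blow-up}\label{sec:proof}
The beams for later steps are present from the start, and they slightly affect the earlier steps. For this reason we choose all strengths simultaneously.

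\begin{proof}[\textbf{Proof of Theorem $\ref{thm:main2}$ and Corollary $\ref{cor:apriori}$}]
Choose $H_{0}\in C_{c}^{\infty}$ with $0\leq H_{0}\leq\Phi$ and $|H_{0}-\Phi|_{\cG_{0}}\leq\ve$. Let $h_{0}$ correspond to $H_{0}$ under \eqref{equ:similarity} at $t=0$. Fix an integer $\bar n$, set $\la_{n,\sC}=0$ for $n>\bar n$, and consider the datum
$$f_{0}^{\la}=h_{0}+g^{\la}(0)\in C_{c}^{\infty}(\R^{6}).$$
By Lemma \ref{lem:local}, applied with larger radii, it has a maximal solution $f$ in the norm $\n{\cdot}$. This solution depends continuously on $\la$, and it continues on $[0,T)$ as long as its norm stays finite. Split off the beam particles that have not yet collided:
$$f=g+h,\qquad g=g^{\la}\exp\Big(-\int_{0}^{t}A[f](t'',x-(t-t'')v,v)\,dt''\Big).$$
Then $(\pa_{t}+v\cdot\nabla_{x})h+A[f]h=Q^{+}(f,f)$, so $h\geq0$. In similarity variables, $H$ solves \eqref{equ:controlled} with
$$a=\tau A[g],\qquad Y=\tau^{\al+1}Q^{+}(g,g+2h).$$
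Since $g\leq g^{\la}$, the solution continues as long as $\n{H}$ stays finite. The norm $\n{H}$ is continuous in time and in $\la$. Let $H_{n}$ be the value of $H$ at $t=t_{n}$.

\textbf{Step 1. One step of the evolution.}
As long as $\n{H}\leq R+2$, Proposition \ref{prop:beams} gives
$$[Y]\leq CT,\qquad(1-CT^{\be\kappa})g^{\la}\leq g\leq g^{\la}.$$
We choose $\eta$ small, and then $T$ small, independently of $\bar n$ and $\la$. Suppose that $\n{H}\leq R+1$ up to time $t_{n-1}$ and that $\n{H_{n-1}}\leq R$. We may assume $[Y]\leq\min(\eta_{0},\delta)$. Lemma \ref{lem:local}(2) and continuity show that the solution exists up to $t_{n}$, with $\n{H}\leq R+1$. By Lemma \ref{lem:realize}, the hypotheses of Lemma \ref{lem:step} hold on the $n$th step. The total dose $D\geq0$ of that step satisfies
\begin{equation}\label{equ:one step}
\n{H_{n}-e^{-D}\cT H_{n-1}}\leq\ve',\qquad\Big|D-\sum_{\sC\in\cG_{n}}\la_{n,\sC}D_{\sC}\Big|\leq\ve'\ \text{ on }\cB.
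\end{equation}

\textbf{Step 2. Choice of the strengths.}
For $1\leq n\leq\bar n$ and $\sC\in\cG_{n}$, define
$$\Xi_{n,\sC}(\la)=\Big(R+2-\sup_{t\leq t_{n}}\n{H}\Big)_{+}\int_{\sC}(H_{n}-\Gamma_{n}).$$
We set $\Xi_{n,\sC}=0$ if $\n{H}$ reaches $R+2$ by time $t_{n}$, which includes the case of earlier breakdown. These functions are continuous on the finite-dimensional cube of strengths. By Brouwer's theorem, the map $\la\mapsto\la+\Xi(\la)$, followed by the projection onto that cube, has a fixed point. At this point,
$$\Xi_{n,\sC}<0\ \Longrightarrow\ \la_{n,\sC}=0,\qquad\Xi_{n,\sC}>0\ \Longrightarrow\ \la_{n,\sC}=1.$$

We show by induction on $n\leq\bar n$ that \eqref{equ:chain} holds and that $\n{H}\leq R+1$ up to $t_{n}$. This is true for $n=0$. Assume it for $n-1$. Proposition \ref{prop:tracking} gives $\n{H_{n-1}}\leq R$, so Step 1 applies. It yields the norm bound and $H_{n}\leq\cT H_{n-1}+\ve w^{-k}$. The first factor of $\Xi_{n,\sC}$ is then positive.

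If $\int_{\sC}(H_{n}-\Gamma_{n})<0$, then $\la_{n,\sC}=0$. By \eqref{equ:dose} and \eqref{equ:one step}, $D\leq\ve'$ on $\sC\setminus\mathcal{E}$. The choice of $\ve'$ and \eqref{equ:surplus} give
$$\int_{\sC}H_{n}\geq\int_{\sC}\cT H_{n-1}-\ve\geq\int_{\sC}\Gamma_{n}-\ve.$$
If $\int_{\sC}(H_{n}-\Gamma_{n})>0$, then $\la_{n,\sC}=1$. Now $e^{-D}\leq e^{\ve'-1/\ve'}\leq\ve'$ on $\sC\setminus\mathcal{E}$, and so $\int_{\sC}H_{n}\leq\ve\leq\int_{\sC}\Gamma_{n}+\ve$. Thus $|H_{n}-\Gamma_{n}|_{\cG_{n}}\leq\ve$, which closes the induction.

Proposition \ref{prop:tracking} also gives $\int_{\Omega}H_{n}\geq\frac12\int\Phi$. At any time $\si$ of the $n$th step, Lemma \ref{lem:local}(2) gives $H_{n}\leq U(\si_{n}-\si)H(\si)+2\eta_{0}$, where $\si_{n}=-\log\tau_{n}$. By the choice of $\eta_{0}$ and the backward invariance of $\Omega$,
\begin{equation}\label{equ:mass}
\int_{\Omega}H(\si)\,dz\geq c>0\qquad\text{for }0\leq t\leq t_{\bar n},
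\end{equation}
with $c$ independent of $\bar n$.

\textbf{Step 3. Propagation of moments.}
Let $\Lambda_{M}=\min(\Lambda,M)$, which is constant along lines. The function $1+|v|^{2}+|x-tv|^{2}$ is a positive collision invariant, so $\Lambda_{M}(v)\leq2^{N}(\Lambda_{M}(v^{*})+\Lambda_{M}(u^{*}))$. Hence $\hat h=\Lambda_{M}h$ satisfies
$$(\pa_{t}+v\cdot\nabla_{x})\hat h\leq2^{N+1}Q^{+}(\hat h+\hat g,h+g).$$
Let $\hat H$ be $\hat h$ in similarity variables. On an interval $I$ of length at most one, starting at $\si'$, \eqref{equ:N} and Proposition \ref{prop:beams}(1) give
$$\sup_{I}\n{\hat H}\leq\n{\hat H(\si')}+C(|I|^{\mu}+T)\big(1+\sup_{I}\n{\hat H}\big).$$
For small $T$ and $|I|$ the last term can be absorbed. We iterate and let $M\to\infty$. For $T'<T$ and $t_{\bar n}\geq T'$, we obtain
\begin{equation}\label{equ:majorant}
0\leq f\leq C_{T'}\Lambda^{-1}+\sum_{n}g_{n}\qquad\text{on }[0,T'],
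\end{equation}
with $C_{T'}$ independent of $\bar n$.

\textbf{Step 4. Passage to the limit.}
Let $f^{\bar n}$ be the solution chosen in Step 2. Along a subsequence, every strength converges as $\bar n\to\infty$. By Proposition \ref{prop:beams}(3), the data converge to $f_{0}=h_{0}+g^{\la}(0)$ in the norms of Theorem \ref{thm:main2}(1). If $\nu=0$, all beams lie in a fixed ball by \eqref{equ:support}. If $\nu>0$, then $S_{n}\to\infty$, so the series is locally finite and $f_{0}$ is smooth.

By \eqref{equ:majorant} and Proposition \ref{prop:beams}(3)--(4), the solutions $f^{\bar n}$ satisfy the hypotheses of Lemma \ref{lem:uniqueness} on $[0,T']$, uniformly in $\bar n$. They therefore converge in $L^{1}_{2}$, uniformly on $[0,T']$, to a function $f$ that obeys \eqref{equ:majorant}. The gain and loss terms converge in $L^{1}$, because their differences have norm at most $\iint|f^{\bar n}-f|A[f^{\bar n}+f]$. So $f$ is a mild solution on $[0,T)$. Lemma \ref{lem:uniqueness} gives the conservation laws and uniqueness.

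The bounds in (2) follow from \eqref{equ:majorant} and Proposition \ref{prop:beams}(3)--(4). For the last of them, note that $g_{n}\lesssim S_{n}^{1/\nu-3-\ga}$ when $\nu>0$, and that the shells $S_{n}/2\leq|v|\leq2S_{n}$ have bounded overlap.

Finally, $f^{\bar n}\geq h$ and $dxdv=\tau^{3+6\be}dz$. So \eqref{equ:mass} gives \eqref{equ:concentration} for $f^{\bar n}$ on $[0,t_{\bar n}]$, and then for $f$ on $[0,T)$. The lower bounds on the norms follow from H\"older's inequality. Taking $\nu=0$ and evaluating $f^{\bar n}$ at $t_{\bar n}$ proves Corollary \ref{cor:apriori}.
\end{proof}

\appendix
\section{Carleman Representation, Averaging and Collision Invariants}
We record the three classical facts from kinetic theory that are used above.

\begin{lemma}[Carleman representation, see {\cite{Vil}}]
With $v^{*}=v+y$ and $u^{*}=v+y'$,
\begin{equation}\label{equ:carleman}
Q^{+}(F,G)(v)=4\int_{\R^{3}}\frac{F(v+y)}{|y|}\int_{y'\perp y}G(v+y')\,|y-y'|^{\ga-1}\,b\Big(\frac{|y'|^{2}-|y|^{2}}{|y'|^{2}+|y|^{2}}\Big)\,dy'dy.
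\end{equation}
\end{lemma}

\begin{lemma}[Velocity averaging, {\cite{GLPS}}]\label{lem:averaging}
Let $I$ be an open interval. Suppose that $f_{j}$ and $(\pa_{t}+v\cdot\nabla_{x})f_{j}$ are bounded in $L^{2}_{loc}(I\times\R^{6})$. Then, for each $\psi\in C_{c}^{\infty}(\R^{3})$, the averages $\int f_{j}\psi\,dv$ are bounded in $H^{1/2}_{loc}(I\times\R^{3})$, and hence relatively compact in $L^{2}_{loc}$.
\end{lemma}

\begin{lemma}[Collision invariants, {\cite[Section 3.1]{CIP}}]\label{lem:invariants}
Let $P$ be measurable and finite almost everywhere. If $P(v^{*})+P(u^{*})=P(v)+P(u)$ for almost every $(v,u,\omega)$, then $P$ is almost everywhere a linear combination of $1,v_{1},v_{2},v_{3},|v|^{2}$.
\end{lemma}

\end{document}
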